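\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.}\ \ }
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{\bf Ultrametricity and Ruelle cascades in nearest-neighbour spin glasses with continuous spins}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Ruelle's probability cascades are random measures on trees with Poisson-Dirichlet weights. They describe the Gibbs measures of mean-field spin glasses, and Parisi's theory predicts the same structure in short-range models. In fixed dimension, earlier proofs perturb the Hamiltonian or assume that the overlap takes finitely many values. We prove the prediction, with neither restriction, for nearest-neighbour models on $\Z^d$, $d\ge2$, with continuous spins and i.i.d.\ edge potentials of full support. The class contains generic vector spin glasses, the gauge glass with all harmonics, and the elastic manifold with disorder at the midpoints of the edges. At every positive temperature and in every translation-covariant metastate, the overlaps are ultrametric and, given the thermodynamic phase, are distributed as in a Ruelle cascade. The reason is that rapidly oscillating pair interactions reproduce arbitrary many-body interactions. We also prove overlap equivalence, show that the law of one replica determines that of all replicas, and show that the window overlaps of the gauge glass on the torus converge to a single cascade.
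\end{abstract}

\section{Introduction}

Let $(R_{ll'})_{l,l'\ge1}$ be a random symmetric non-negative definite array with entries in $[-1,1]$, whose law is invariant under finite permutations of the indices. Denote by $\zeta$ the law of $R_{12}$. The array satisfies the {\it Ghirlanda-Guerra identities} (\cite{GG}) if
\begin{equation}\label{GG}
{\rm Law}\big(R_{1,n+1}\,\big|\,(R_{ll'})_{l<l'\le n}\big)=\frac1n\,\zeta+\frac1n\sum_{l=2}^n\delta_{R_{1l}},\qquad n\ge2.
\end{equation}
By Panchenko's ultrametricity theorem \cite{Pa} and Talagrand's positivity principle, (\ref{GG}) implies
\begin{equation}\label{UM}
R_{12}\ge\min\{R_{13},R_{23}\}\ge0\quad\mbox{a.s.},
\end{equation}
and the law of the off-diagonal entries is then determined by $\zeta$; see \cite[Theorems 1.7, 2.13, 2.14 and 2.16]{Pb}. We denote this law by ${\rm RPC}(\zeta)$. For finitely supported $\zeta$ it is generated by a {\it Ruelle probability cascade} (\cite{Ru}), and in general it is a limit of such laws.

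In a spin glass, $R_{ll'}$ is the overlap of two replicas, that is, of two independent samples from one Gibbs measure. The inequality (\ref{UM}) is the central structural assertion of replica symmetry breaking theory (\cite{MPV}). Its rigorous study began with (\ref{GG}) and with stochastic stability (\cite{AC}). Arguin and Aizenman \cite{AA} derived it from stability when the overlap takes finitely many values. Panchenko's theorem gave it for generic or perturbed mean-field models. Aronow and Lopatto \cite{AL} have recently removed the perturbation for mixed even $p$-spin models.

Whether short-range models such as that of Edwards and Anderson \cite{EA} behave in the same way is an old and disputed question (\cite{FH,NS}). Its natural setting is the metastate (\cite{AW,NS}), a random infinite volume Gibbs measure that transforms covariantly with the disorder. For the link overlap, the first moment of (\ref{GG}) is known after averaging over the temperature (\cite{CG}), and stochastic stability is known at every temperature (\cite{AD}). Contucci, Mingione and Starr \cite{CMS} obtained the full identities after adding many-body perturbations to the Hamiltonian. For Ising spins with short-range mixed $p$-spin interactions, Newman, Read and Stein \cite{NRS} showed that all pure states in one Gibbs state are macroscopically alike. Continuing \cite{ANS}, Read \cite{Re} proved for such models that countably many pure states must have Poisson-Dirichlet weights, and that they are ultrametric if the overlap takes finitely many values. He left open the exclusion of non-ultrametric states in general. Most recently, Aronow, Lopatto, Marinari and Parisi \cite{ALMP} identified the window overlaps of the unperturbed Edwards-Anderson model in a Gaussian field in the limit $d\to\infty$. The corresponding question for elastic manifolds in $\R^N$ goes back to M\'ezard and Parisi \cite{MP}; rigorous results on replica symmetry breaking as $N\to\infty$ are in \cite{BK}.

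The present paper proves (\ref{GG}) and (\ref{UM}) in fixed dimension, for unperturbed nearest-neighbour pair interactions between continuous spins. We assume that the random edge potential has full support among the functions of one edge variable. A typical example is the gauge glass with Hamiltonian
\begin{equation}\label{gauge}
\sum_{e=(x,y)}\ \sum_{k\ge1}b_k\,{\rm Re}\big(z_{e,k}\,e^{2\pi ik(\sigma_y-\sigma_x)}\big),\qquad \sigma_x\in\T=\R/\Z,
\end{equation}
where the $z_{e,k}$ are independent standard Gaussian vectors in $\mathbb C=\R^2$, $b_k>0$ and $\sum_kb_k<\infty$. The coefficients $b_2,b_3,\dots$ may be arbitrarily small.

The difficulty in a nearest-neighbour model is the following. A local change of the disorder multiplies the Gibbs measure by a product of edge factors, whereas the higher moments in (\ref{GG}) involve products of observables at distant places. Many-body interactions can be simulated by pair interactions with auxiliary spins (\cite{DC}), but on a fixed lattice the auxiliary spins would have to be taken out of the system under study. We use instead the fine digits of the spins already present. They are asymptotically independent of everything else, and they can carry information around a cycle of any length.

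Three limitations should be stated. The method needs an infinite dimensional space of edge potentials, so it does not cover the Ising Edwards-Anderson model. The overlaps are taken in large windows after the thermodynamic limit. Finally, we do not decide whether replica symmetry is broken; the cascade may be trivial.

Section 2 contains the main theorem and its proof. In Section 3 we construct metastates from finite volume measures, show that for compact spins every invariant Gibbs state arises from a metastate, and prove convergence of the gauge glass along the full sequence of tori. Section 4 extends the main theorem to non-Gaussian disorder. For Gibbs measures, the multiparameter ergodic theorem and the ergodic decomposition, our reference is \cite{Ge}.

\section{The infinite volume model}

Fix $d\ge2$. Let $E$ be the set of edges $e=(x,x+{\bf e}_i)$ of $\Z^d$, let $\tau_x$ denote translation by $x$, and put $\Lambda_\ell=\{-\ell+1,\dots,\ell\}^d$. A model consists of a spin space $S$ with a probability measure $\lambda$, a continuous function $U$ on $S\times S$, and a map $\xi:S\times S\to X$. We consider three cases.
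\begin{itemize}
\item[(A)] $S$ is a compact metric space, $\lambda$ has no atoms, $X=S\times S$ and $\xi(s,s')=(s,s')$.
\item[(B)] $S=X=\T$, $\lambda$ is Lebesgue measure and $\xi(s,s')=s'-s$.
\item[(C)] $S=X=\R^N$, $\lambda(ds)\propto e^{-\mu|s|^2/2}ds$, $U(s,s')=-\kappa|s-s'|^2$ with $\mu,\kappa>0$, and $\xi(s,s')=(s+s')/2$.
\end{itemize}
For $\sigma\in\Omega=S^{\Z^d}$ and $e=(x,y)$, we call $\xi_e=\xi(\sigma_x,\sigma_y)$ an {\it edge variable}.

The disorder $V=(V_e)_{e\in E}$ is an i.i.d.\ family of centred Gaussian random elements of $C(S\times S)$ with bounded variance. Here $C(S\times S)$ has the topology of locally uniform convergence. The Cameron-Martin space $\mathcal H$ of $V_e$ consists of bounded continuous functions. Throughout Sections 2 and 3 we assume:
\begin{itemize}
\item[(G)] For every $\psi\in C_c(X)$, the function $\psi\circ\xi$ is a uniform limit of functions in $\mathcal H+\R$.
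\end{itemize}
The inverse temperature is absorbed in the data, which does not affect (G).

In case (A), let $S$ be a unit sphere and let $V_e$ have covariance $\sum_{p,q\ge0}b_{pq}(s\cdot t)^p(s'\cdot t')^q$ with $0<b_{pq}\le C2^{-p-q}$. Then $\mathcal H$ contains all polynomials, so (G) holds. In case (B), the model (\ref{gauge}) satisfies (G), since $\mathcal H+\R$ contains all trigonometric polynomials in $\xi$. In case (C), let $V_e=W_e\circ\xi$, where $W_e$ is a continuous stationary Gaussian field on $\R^N$ with a positive continuous spectral density. The Cameron-Martin space of $W_e$ contains the real Fourier transforms of functions in $C_c(\R^N)$, so (G) holds again. This is the elastic manifold with the potential sampled at the midpoints of the edges. Independent stationary Gaussian potentials at the sites may be added.

For finite $\Lambda\subset\Z^d$, put
\[
H_\Lambda(\sigma)=\sum_{e=(x,y):\ \{x,y\}\cap\Lambda\ne\emptyset}(U+V_e)(\sigma_x,\sigma_y).
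\]
A probability measure $\Gamma$ on $\Omega$ is a {\it Gibbs measure} for $V$ if, for each such $\Lambda$, its conditional law given $\sigma_{\Lambda^c}$ has density proportional to $e^{H_\Lambda}$ with respect to $\lambda^\Lambda$. For $w\ge0$ with $0<\Gamma(w)<\infty$, write $\Gamma^w=w\Gamma/\Gamma(w)$. A {\it metastate} is a joint law $\PP$ of the disorder $V$ and a random probability measure $\Gamma$ with the following properties.
\begin{itemize}
\item[(M1)] $\PP$ is translation invariant.
\item[(M2)] Almost surely, $\Gamma$ is a Gibbs measure for $V$.
\item[(M3)] Let $\psi\in\mathcal H^E$ be finitely supported, let $w=\exp\sum_{e=(x,y)}\psi_e(\sigma_x,\sigma_y)$, and let $D_\psi$ be the density of the law of $V+\psi$ with respect to that of $V$. Then, for bounded Borel $F$,
\[
\E[F(V+\psi,\Gamma^w)]=\E[F(V,\Gamma)D_\psi(V)].
\]
\end{itemize}
Property (M3) is the usual covariance under local changes of the disorder.

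We extend $\PP$ by replicas $\sigma^1,\sigma^2,\dots$, which are i.i.d.\ with law $\Gamma$ given $(V,\Gamma)$. Let $\xi^l$ be the family of edge variables of $\sigma^l$. We write $\langle\cdot\rangle_w$ for integration of the replicas with respect to $\Gamma^w$, and $\langle\cdot\rangle=\langle\cdot\rangle_1$.

A {\it local observable} is a bounded Borel function of finitely many edge variables. Given a finite vector $\Phi$ of local observables with $|\Phi|\le1$, define the window overlap and the {\it overlap} by
\[
R^\ell_{ll'}=\frac1{|\Lambda_\ell|}\sum_{x\in\Lambda_\ell}\Phi(\tau_x\sigma^l)\cdot\Phi(\tau_x\sigma^{l'}),\qquad R_{ll'}=\limsup_{\ell\to\infty}R^\ell_{ll'}.
\]
The {\it phase} of the replica $\sigma^l$ is the weak limit
\[
\Theta_l=\lim_{\ell\to\infty}\frac1{|\Lambda_\ell|}\sum_{x\in\Lambda_\ell}\delta_{\tau_x(V,\xi^l)},
\]
with a cemetery value when the limit does not exist. By (M1) and the ergodic theorem, both sequences converge almost surely. By the ergodic decomposition, every translation invariant function of $(V,\xi^1)$ is almost surely a function of $\Theta_1$.

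Our main theorem is the following.

\begin{thm}\label{main}
Let $\PP$ be a metastate and let $R$ and $R'$ be two overlaps.

\noindent{\rm (i)} Almost surely, all replicas have the same phase $\Theta$.

\noindent{\rm (ii)} For almost every $\theta$, the array of pairs ${\bf R}_{ll'}=(R_{ll'},R'_{ll'})$ satisfies (\ref{GG}) under $\PP_\theta=\PP(\cdot\,|\,\Theta=\theta)$, with $\zeta$ replaced by the law of ${\bf R}_{12}$. In particular, $R$ has law ${\rm RPC}(\zeta_\theta)$ under $\PP_\theta$ for some $\zeta_\theta$, and (\ref{UM}) holds $\PP$-almost surely.

\noindent{\rm (iii)} Almost surely, $(R_{12}-R_{34})(R'_{12}-R'_{34})\ge0$.

\noindent{\rm (iv)} If two metastates give the same law to $(V,\xi^1)$, then they give the same law to $(V,\xi^1,\xi^2,\dots)$.
\end{thm}

Part (i) is the analogue of the single-replica equivalence of \cite{NRS}. Part (iii) is the overlap equivalence of \cite{PR}. We first show that pair interactions can imitate all local interactions.

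\subsection{Weak density of nearest-neighbour weights}

A {\it weight} is a non-negative local observable that is not almost everywhere zero for the product of the measures $\lambda$. A {\it nearest-neighbour weight} is a weight of the form $\prod_{e\in B}w_e(\xi_e)$, with $B$ finite and each $w_e$ bounded, Borel and non-negative. We write $w_k\rightharpoonup w$ if these functions are uniformly bounded, depend only on the spins in one finite set $\Lambda$, and satisfy
\[
\int gw_k\,d\lambda^\Lambda\to\int gw\,d\lambda^\Lambda,\qquad g\in L^1(\lambda^\Lambda).
\]
The property is unaffected by enlarging $\Lambda$, and it follows from bounded almost everywhere convergence.

\begin{pro}\label{dense}
Let $\mathcal W$ be a class of weights that contains the nearest-neighbour weights. Suppose that $\mathcal W$ contains every weight $w$ such that $w_k\rightharpoonup w$ for some $w_k\in\mathcal W$. Then $\mathcal W$ contains all weights.
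\end{pro}

\pf Let $w$ be a weight that depends on the edges inside $\Lambda=\Lambda_\ell$. Since $d\ge2$ and the side length is even, $\Lambda$ has a Hamiltonian cycle $x_0,x_1,\dots,x_r=x_0$. Let $e_i$ be the edge joining $x_i$ and $x_{i+1}$. Put $\epsilon_i=1$ in cases (A) and (B), and $\epsilon_i=(-1)^i$ in case (C). Note that $r$ is even.

The variables $\xi_{e_0},\dots,\xi_{e_{r-1}}$ determine all edge variables inside $\Lambda$. This is clear in case (A). In the other two cases they determine all differences $\epsilon_j\sigma_{x_j}-\epsilon_i\sigma_{x_i}$, and adjacent sites have indices of opposite parity. Choose refining finite partitions of $X$ that generate the Borel $\sigma$-algebra. By martingale convergence, it suffices to treat weights of the form
\[
w=W(c_0,\dots,c_{r-1}),\qquad c_i=c(\xi_{e_i}),
\]
where $c:X\to\{0,\dots,m-1\}$ is Borel and $W\ge0$.

Choose a Borel map $\iota:S\to\T$ whose law under $\lambda$ is absolutely continuous. In case (A) one exists because $\lambda$ has no atoms. In case (B) take the identity, and in case (C) take the first coordinate modulo one. Put $a_i=\epsilon_i\iota(\sigma_{x_i})$. In all three cases,
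\begin{equation}\label{incr}
a_{i+1}-a_i\ \mbox{ is a Borel function of }\xi_{e_i}.
\end{equation}
For $g\in L^1(\lambda^\Lambda)$, the image of $g\lambda^\Lambda$ under $a=(a_0,\dots,a_{r-1})$ is absolutely continuous on $\T^r$. The Riemann-Lebesgue lemma and approximation by trigonometric polynomials therefore give
\begin{equation}\label{RL}
F(ka)\rightharpoonup\int_{\T^r}F(u)\,du\quad\mbox{as }k\to\infty,\qquad F\in C(\T^r).
\end{equation}

We now let the variables $ka_i$ accumulate the digits $c_i$ along the cycle. Put $M=m^r$. For ${\bf c}=(c_0,\dots,c_{r-1})$, the points $t({\bf c})=M^{-1}\sum_im^ic_i$ of $\T$ are at mutual distance at least $1/M$. Hence there is a continuous function $\widetilde W\ge0$ on $\T$ that equals $W({\bf c})$ within distance $1/(4M)$ of $t({\bf c})$. Let $\rho$ be a continuous probability density on $\T$ supported within distance $1/(4rM)$ of zero. Define
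\[
F_{\bf c}(u)=\widetilde W\Big(u_{r-1}-u_0+\frac{m^{r-1}c_{r-1}}M\Big)\prod_{i=0}^{r-2}\rho\Big(u_{i+1}-u_i-\frac{m^ic_i}M\Big),\qquad u\in\T^r.
\]
Change variables to $u_0$ and $v_i=u_{i+1}-u_i-m^ic_i/M$, $0\le i\le r-2$. The argument of $\widetilde W$ becomes $t({\bf c})+\sum_iv_i$. On the support of the product, this is within $1/(4M)$ of $t({\bf c})$. Thus
\begin{equation}\label{int}
\int_{\T^r}F_{\bf c}(u)\,du=W({\bf c}).
\end{equation}
Set $w_k(\sigma)=F_{{\bf c}(\sigma)}(ka(\sigma))$. Since ${\bf c}(\sigma)$ takes finitely many values, (\ref{RL}) and (\ref{int}) give $w_k\rightharpoonup w$. In particular, $w_k$ has positive integral for large $k$. By (\ref{incr}), each of its $r$ factors is a function of one edge variable. So $w_k$ is a nearest-neighbour weight, and $w\in\mathcal W$. \eop

Call a bounded Borel function $f(V,\sigma^1,\dots,\sigma^n)$ {\it macroscopic} if it is unchanged when finitely many potentials and spins are altered. Bounded Borel functions of overlaps and phases are macroscopic and translation invariant.

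\begin{pro}\label{transfer}
Let $\PP$ and $\PP'$ be metastates, let $f$ and $f'$ be macroscopic, and let $h$ be a local observable. If
\begin{equation}\label{tr}
\E\big[\langle f\,h(\sigma^1)\rangle_w\,\big|\,V\big]=\E'\big[\langle f'h(\sigma^1)\rangle_w\,\big|\,V\big]\quad\mbox{for a.e. }V
\end{equation}
holds for $w=1$, then it holds for every weight $w$.
\end{pro}

\pf We first check that (\ref{tr}) passes to limits. Let $w_k\rightharpoonup w$, where all the functions are non-negative with positive integral. Choose $\Lambda$ so that they, and $h$, depend only on $\sigma_\Lambda$. Let $\gamma(\cdot\,|\,\sigma)$ be the conditional expectation under $\Gamma$ given $\sigma_{\Lambda^c}$. Since $f$ does not depend on the spins in $\Lambda$,
\[
\langle f\,h(\sigma^1)\rangle_{w_k}=\frac1{\Gamma(w_k)^n}\Big\langle f\,\gamma(hw_k|\sigma^1)\prod_{l=2}^n\gamma(w_k|\sigma^l)\Big\rangle .
\]
By (M2), $\gamma(\cdot\,|\,\sigma)$ has a strictly positive density with respect to $\lambda^\Lambda$. Hence every factor converges boundedly, and $\Gamma(w_k)\to\Gamma(w)>0$. So the left side converges almost surely to $\langle fh(\sigma^1)\rangle_w$. It is bounded by $\|f\|_\infty\|h\|_\infty$, and the conditional expectations converge as well.

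Next let $\psi$ and $w$ be as in (M3), and let $G$ be bounded and Borel. Since $f(V+\psi,\cdot)=f(V,\cdot)$,
\[
\E\big[G(V+\psi)\langle fh(\sigma^1)\rangle_w\big]=\E\big[G(V)D_\psi(V)\langle fh(\sigma^1)\rangle\big].
\]
The same holds for $\PP'$ and $f'$, and the two right sides agree by hypothesis. This proves (\ref{tr}) for such $w$.

Constant factors do not change $\Gamma^w$. By (G) and the first step, (\ref{tr}) therefore holds for $w=\exp\sum_{e\in B}\psi_e(\xi_e)$ with $B$ finite and $\psi_e\in C_c(X)$. By bounded almost everywhere approximation, it holds for bounded Borel $\psi_e$. Taking $\psi_e=\log(w_e+\delta)$ and letting $\delta\downarrow0$, we obtain it for all nearest-neighbour weights. Proposition \ref{dense} completes the proof. \eop

\subsection{Proof of Theorem \ref{main}}

Let $\phi$ be a local observable and let $F$ be a bounded function of $V$ and $n$ replicas. For small $|t|$, the function $1+t\phi$ is a weight, and
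\begin{equation}\label{der}
\frac d{dt}\Big|_{t=0}\langle F\rangle_{1+t\phi}=\Big\langle F\Big(\sum_{l=1}^n\phi(\sigma^l)-n\phi(\sigma^{n+1})\Big)\Big\rangle .
\end{equation}
The difference quotients are uniformly bounded, so we may differentiate under expectations.

\medskip\noindent(i) Let $g$ be bounded and Borel. The function $\E[g(\Theta_1)|V]$ is translation invariant. Since $V$ is i.i.d., it is constant. Apply Proposition \ref{transfer} with $\PP'=\PP$, $h=1$, $f=g(\Theta_1)$ and $f'$ equal to this constant. It shows that $\E[G(V)\langle g(\Theta_1)\rangle_w]$ does not depend on the weight $w$, for bounded Borel $G$. By (\ref{der}) and the symmetry of the replicas,
\[
\E\big[(g(\Theta_1)-g(\Theta_2))\,G(V)\phi(\sigma^1)\big]=0 .
\]
By the monotone class theorem, $G(V)\phi(\sigma^1)$ can be replaced by any bounded Borel function of $(V,\xi^1)$. Choosing $g(\Theta_1)$ gives $\E[(g(\Theta_1)-g(\Theta_2))^2]=0$. A countable separating family of functions $g$ yields (i).

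\medskip\noindent(ii) Let $f$ be a bounded Borel function of $\Theta_1$ and $({\bf R}_{ll'})_{l<l'\le n}$. The function $\E[f|V,\xi^1]$ is translation invariant. Hence it equals $\bar f=\E[f|\Theta_1]$, which is macroscopic. Thus, for every local observable $h$, (\ref{tr}) holds with $\PP'=\PP$, $f'=\bar f$ and $w=1$. By Proposition \ref{transfer} and (\ref{der}),
\[
\E\Big[fh(\sigma^1)\Big(\sum_{l=1}^n\phi(\sigma^l)-n\phi(\sigma^{n+1})\Big)\Big]=\E\big[\bar fh(\sigma^1)\big(\phi(\sigma^1)-\phi(\sigma^2)\big)\big].
\]
The terms containing $\phi(\sigma^1)$ cancel, because $\bar f=\E[f|V,\xi^1]$. With $K_{1l}=h(\sigma^1)\phi(\sigma^l)$, we are left with
\begin{equation}\label{K}
n\E[fK_{1,n+1}]=\E[\bar fK_{12}]+\sum_{l=2}^n\E[fK_{1l}].
\end{equation}

A polynomial in the two window overlaps of $\sigma^1$ and $\sigma^l$ is a finite sum of kernels $h(\sigma^1)\phi(\sigma^l)$. So (\ref{K}) holds for it. Letting $\ell\to\infty$, we get (\ref{K}) for $K_{1l}=K({\bf R}_{1l})$ with $K$ a polynomial. By (i),
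\[
\E[\bar fK_{12}]=\E\big[\E[f|\Theta]\,\E[K_{12}|\Theta]\big].
\]
Since $f$ may contain an arbitrary bounded function of $\Theta$ as a factor, for almost every $\theta$ we have
\[
n\E_\theta[fK({\bf R}_{1,n+1})]=\E_\theta[f]\,\E_\theta[K({\bf R}_{12})]+\sum_{l=2}^n\E_\theta[fK({\bf R}_{1l})].
\]
Apply this to the countably many monomials $f$ and $K$ in the overlaps. As the overlaps are bounded, (\ref{GG}) follows for ${\bf R}$, and hence for $R$. The array $R$ is non-negative definite, being a limit of Gram matrices. By (i), its law under $\PP_\theta$ is invariant under permutations. The results quoted in the Introduction now give the remaining assertions.

\medskip\noindent(iii) We use the synchronization argument of \cite{Pc}. The array $(R+R')/2$ is also an overlap, so $R$, $R'$ and $R+R'$ all satisfy (\ref{UM}). Suppose that $R_{12}>R_{13}$ and $R'_{12}<R'_{13}$. Then $R_{23}=R_{13}$ and $R'_{23}=R'_{12}$, so
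\[
R_{23}+R'_{23}<\min\{R_{12}+R'_{12},\,R_{13}+R'_{13}\}.
\]
This event therefore has probability zero. Let $\nu$ be the law of ${\bf R}_{12}$ under $\PP_\theta$. By (ii),
\[
\PP_\theta({\bf R}_{12}\in A_1,\ {\bf R}_{13}\in A_2)\ge\tfrac12\nu(A_1)\nu(A_2).
\]
It follows that the support of $\nu$ does not contain points $(q_1,q_1')$ and $(q_2,q_2')$ with $q_1>q_2$ and $q_1'<q_2'$. Both ${\bf R}_{12}$ and ${\bf R}_{34}$ lie in this support almost surely, which proves (iii).

\medskip\noindent(iv) Let $\PP$ and $\PP'$ be the two metastates. Then (\ref{tr}) holds with $f=f'=1$ for every $h$, first for $w=1$ and hence for every weight. Take $w=1+t\phi$ and $h=\phi/w$. For bounded Borel $G$ and small $|t|$, we obtain
\[
\E\Big[\frac{G(V)\Gamma(\phi)}{1+t\Gamma(\phi)}\Big]=\E'\Big[\frac{G(V)\Gamma(\phi)}{1+t\Gamma(\phi)}\Big].
\]
Expanding in $t$ shows that $G(V)\Gamma(\phi)^n$ has the same expectation under both laws. By polarization, so does $G(V)\prod_{l\le n}\Gamma(\phi_l)$. These expectations determine the law of $(V,\xi^1,\xi^2,\dots)$. \eop

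\subsection{Further properties}

For $q\in(0,1]$, write $l\sim_ql'$ if $l=l'$ or $R_{ll'}\ge q$. By (\ref{UM}), this is almost surely an equivalence relation. The asymptotic frequencies of its classes are the Gibbs weights of the clusters at level $q$. The following consequence of (\ref{GG}) is standard.

\begin{pro}
For almost every $\theta$ such that $\alpha=\zeta_\theta([0,q))\in(0,1)$, the ranked frequencies of the classes of $\sim_q$ have the Poisson-Dirichlet law ${\rm PD}(\alpha,0)$ under $\PP_\theta$.
\end{pro}

\pf By (\ref{GG}) and symmetry, replica $n+1$ joins a given class containing $j$ of the first $n$ replicas with conditional probability $[(1-\alpha)+(j-1)]/n=(j-\alpha)/n$. This is the Chinese restaurant rule with parameters $(\alpha,0)$, whose ranked frequencies have law ${\rm PD}(\alpha,0)$ (\cite[Chapter 3]{Pi}). \eop

For the elastic manifold, the usual order parameter is the mean square distance. Put $\eta(\sigma)=(\xi_{(0,{\bf e}_i)})_{i\le d}$ and
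\[
D_{ll'}=\lim_{\ell\to\infty}\frac1{|\Lambda_\ell|}\sum_{x\in\Lambda_\ell}|\eta(\tau_x\sigma^l)-\eta(\tau_x\sigma^{l'})|^2 .
\]

\begin{pro}
In case {\rm (C)}, let $\PP$ be a metastate with $\E|\sigma^1_0|^2<\infty$. Then $D_{12}\le\max\{D_{13},D_{23}\}$ almost surely.
\end{pro}

\pf Let $R$ be the overlap defined by $\Phi=k^{-1}\eta1_{\{|\eta|\le k\}}$. The self-overlap $R_{ll}$ is almost surely the integral of $|\Phi|^2$ against $\Theta_l$, so it does not depend on $l$. By (\ref{UM}), the array $k^2(R_{ll}+R_{l'l'}-2R_{ll'})$ satisfies the asserted inequality. As $k\to\infty$, it converges to $D_{ll'}$ in $L^1$. \eop

\section{The finite volume model and approximation}

Identify $\Lambda_L$, $L\ge2$, with the torus of side $2L$. Let $V^L$ be the periodic extension of the potentials on the edges $(x,x+{\bf e}_i)$, $x\in\Lambda_L$. Let $\Gamma_L$ be the Gibbs measure on the torus, viewed as a measure on the periodic configurations in $\Omega$. Denote by $\PP_L$ the law of $(V^L,\Gamma_L)$. Below, $C$ denotes constants independent of $L$.

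\subsection{Periodic limits}

The next construction is due to Aizenman and Wehr \cite{AW}. We give the proof because the spins may be unbounded.

\begin{pro}\label{per}
The sequence $(\PP_L)$ is tight, and each limit point is a metastate. In case {\rm (C)}, each limit point satisfies $\E|\sigma_0^1|^2<\infty$.
\end{pro}

\pf Tightness is immediate when $S$ is compact. In case (C), let $Z_L$ be the partition function, and let $Z_L'$ be the partition function with the extra factor $\exp(\frac\mu4\sum_{x\in\Lambda_L}|\sigma_x|^2)$. By Jensen's inequality,
\[
\frac\mu4|\Lambda_L|\,\E\,\Gamma_L(|\sigma_0|^2)\le\E\log Z_L'-\E\log Z_L .
\]
Since $U\le0$ and $V_e$ has bounded variance, $\E\log Z'_L\le\log\E Z_L'\le C|\Lambda_L|$. Jensen's inequality also gives $\E\log Z_L\ge d|\Lambda_L|\int U\,d\lambda^2$. So the second moments are bounded. This proves tightness and the last assertion.

Property (M1) holds for each $\PP_L$. A measure $\Gamma$ is Gibbs for $V$ if and only if, for every finite $\Lambda$, the measure
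\[
e^{H_\Lambda(s,\sigma_{\Lambda^c})}\,\lambda^\Lambda(ds)\,\Gamma(d\sigma)
\]
is invariant under the exchange of $s$ and $\sigma_\Lambda$. It is enough to test this on countably many compactly supported continuous functions of finitely many coordinates, these coordinates including all those that enter $H_\Lambda$. Each test defines a closed set of pairs $(V,\Gamma)$ that has full $\PP_L$-measure for large $L$. This gives (M2).

Changing $V$ to $V+\psi$ changes $\Gamma_L$ to $\Gamma_L^w$. So the identity in (M3) holds under $\PP_L$ for large $L$, if $F$ depends on $\Gamma$ and finitely many potentials. For bounded continuous $F$ it passes to the limit. Indeed, $\Gamma\mapsto\Gamma^w$ is continuous, and $D_\psi$ is an integrable function of finitely many potentials, whose law does not depend on large $L$. \eop

\subsection{Metastates with a prescribed barycentre}

An {\it invariant Gibbs state} is a translation invariant joint law $\Q$ of the disorder $V$ and a configuration $\sigma$, under which the conditional law of $\sigma$ given $V$ is almost surely Gibbs for $V$. The law of $(V,\sigma^1)$ under a metastate, called its {\it barycentre}, is an example. Such a state can always be decomposed into pure states (\cite{CJK}), but that decomposition need not satisfy (M3). We show that a decomposition satisfying (M3) exists, so that Theorem \ref{main} applies however the state was selected. The argument adapts the classical description of tangent functionals to the pressure (\cite{LR}).

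\begin{thm}\label{bary}
In cases {\rm (A)} and {\rm (B)}, every invariant Gibbs state $\Q$ is the barycentre of a metastate. The law of $(V,\xi^1,\xi^2,\dots)$ under this metastate is unique. In case {\rm (A)}, metastates and invariant Gibbs states are therefore in bijection.
\end{thm}

\pf Uniqueness is Theorem \ref{main}(iv). Let $\phi$ be a bounded continuous function of finitely many potentials and spins. Define
\[
Y_L=\sum_{x\in\Lambda_L}\phi(\tau_xV^L,\tau_x\sigma),\qquad p_L(\ep)=\frac1{|\Lambda_L|}\E\log\Gamma_L(e^{\ep Y_L}).
\]
Let $B_L$ be the sum of $\|U+V_e\|_\infty$ over the edges with exactly one endpoint in $\Lambda_L$. Then $\E B_L\le CL^{d-1}$. By the Gibbs property, the law of $\sigma_{\Lambda_L}$ under $\Q(\cdot|V)$ has density at most $e^{4B_L}$ with respect to its law under $\Gamma_L$. Regard $Y_L$ as a function of $\sigma_{\Lambda_L}$ by periodic extension. Jensen's inequality gives
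\[
\log\Gamma_L(e^{\ep Y_L})\ge\ep\,\Q(Y_L|V)-4B_L .
\]
Only $O(L^{d-1})$ terms of $Y_L$ are affected by the periodic extension. Hence
\begin{equation}\label{low}
p_L(\ep)\ge\ep\,\Q(\phi)-C/L,\qquad|\ep|\le1 .
\end{equation}
Put $\ep_L=L^{-1/2}$. Since $p_L$ is convex and $p_L(0)=0$, we get $p_L'(\ep_L)\ge\Q(\phi)-C\ep_L$.

Let $\Gamma^*_L$ be $\Gamma_L$ reweighted by $e^{\ep_LY_L}$, and let $\PP^*$ be a limit point of the laws of $(V^L,\Gamma_L^*)$. These laws are translation invariant, and $p_L'(\ep_L)=\E\,\Gamma_L^*(\phi(V^L,\cdot))$. Thus
\begin{equation}\label{sep}
\E^*[\phi(V,\sigma^1)]\ge\Q(\phi).
\end{equation}
A fixed finite set of spins and potentials enters a bounded number of terms of $Y_L$. Deleting these terms changes $\Gamma_L^*$ by $O(\ep_L)$ in total variation. It also restores, for these spins and potentials, the exact identities used for (M2) and (M3) in the proof of Proposition \ref{per}. Hence $\PP^*$ is a metastate.

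The same proof shows that (M1)--(M3) are closed conditions. Since $S$ is compact, the barycentres of metastates form a compact convex set. If $\Q$ were outside it, the Hahn-Banach theorem would give a bounded continuous $\phi$ whose $\Q$-mean exceeds its maximal mean over this set. By tightness, $\phi$ can be chosen to depend on finitely many coordinates. This contradicts (\ref{sep}). \eop

\subsection{Convergence of the gauge glass}

For the gauge glass, neither subsequences nor conditioning on the phase are needed. We use the strong log-concavity of the disorder given one replica, an idea used for Ising spins in \cite{ALMP} and in the works cited there.

\begin{thm}\label{conv}
Consider the model (\ref{gauge}), with $U=0$. The law of $(V^L,\xi^1,\xi^2,\dots)$ under $\PP_L$ converges as $L\to\infty$, and the phase of the limit is deterministic. Consequently, for each continuous $\Phi$ there is a probability measure $\zeta$ on $[0,1]$ such that
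\[
\lim_{\ell\to\infty}\lim_{L\to\infty}{\rm Law}_{\PP_L}\big((R^\ell_{ll'})_{l<l'}\big)={\rm RPC}(\zeta).
\]
\end{thm}

\pf Define $(O_\sigma z)_{e,k}=z_{e,k}e^{2\pi ik\xi_e}$ and ${\bf y}=O_\sigma z$. The maps $O_\sigma$ form an orthogonal action of the group of configurations. Each coordinate of ${\bf y}$ is a continuous function of $(V,\sigma)$. Let $\phi$ be a smooth compactly supported function of finitely many coordinates of ${\bf y}$, and define $Y_L$ and $p_L$ as above. As a function of ${\bf y}$ on the torus, $Y_L$ satisfies $|\nabla Y_L|^2\le C|\Lambda_L|$, and its Hessian has operator norm at most $C$. Put
\[
A({\bf y})=\sum_{e,k}b_k{\rm Re}\,{\bf y}_{e,k}+\ep Y_L({\bf y}),\qquad Z(z)=\int e^{A(O_\sigma z)}\lambda^{\Lambda_L}(d\sigma).
\]

Sample $\sigma$ from $\Gamma_L$ reweighted by $e^{\ep Y_L}$. Both $Z$ and the Gaussian measure are invariant under the action. Hence $({\bf y},\sigma)$ has density $e^{A({\bf y})}/Z({\bf y})$ with respect to the product of the Gaussian measure and $\lambda^{\Lambda_L}$. In particular, $\sigma$ is uniform and independent of ${\bf y}$. The Hessian of $\log Z$ is a covariance matrix plus an average of orthogonal conjugates of Hessians of $A$. So the Hessian of $\log Z-A$ is bounded below by $-2C|\ep|$. For small $|\ep|$, the Brascamp-Lieb inequality \cite[Theorem 4.1]{BL} gives
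\begin{equation}\label{BL}
{\rm Var}\,F({\bf y})\le2\,\E|\nabla F({\bf y})|^2
\end{equation}
for smooth bounded Lipschitz functions $F$ of finitely many coordinates. Here one first keeps finitely many harmonics. One then passes to the limit, using the almost sure uniform convergence of the series (\ref{gauge}).

By (\ref{BL}), $p_L''(\ep)\le|\Lambda_L|^{-1}{\rm Var}\,Y_L\le C$ for small $|\ep|$. Let $\Q$ be the barycentre of a limit point of $(\PP_L)$. Using (\ref{low}) with $\ep=\pm L^{-1/2}$, we find
\[
|p_L'(0)-\Q(\phi)|\le CL^{-1/2}.
\]
Hence ${\bf y}$ has the same law under all limit points. Under each of them, $\sigma$ is i.i.d.\ uniform and independent of ${\bf y}$. So all limit points have the same barycentre, and Theorem \ref{main}(iv) gives the asserted convergence.

By (\ref{BL}) with $\ep=0$, the average of the translates of $\phi$ over $\Lambda_\ell$ has variance at most $C/|\Lambda_\ell|$ under $\Q$. Thus ${\bf y}$ is ergodic. The pair formed by an ergodic field and an independent i.i.d.\ field is ergodic, so $(V,\xi^1)$ is ergodic and $\Theta$ is deterministic. The last assertion follows from Theorem \ref{main}(ii) and the almost sure convergence of $R^\ell$ to $R$. \eop

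\section{Models with general disorder}

\subsection{Non-Gaussian potentials}

Consider case (A) or (B). Let the $V_e$ be i.i.d.\ random elements of $C(S\times S)$ with an arbitrary law, and let $\mathcal V$ be its topological support. In place of (G), assume
\begin{equation}\label{supp}
\mathcal V+\psi\circ\xi\subset\mathcal V,\qquad\psi\in C(X).
\end{equation}
This holds if $V_e=W_e\circ\xi$ and $W_e$ has full support in $C(X)$. For finite $B\subset E$, let $\Gamma^{(B)}$ be $\Gamma$ reweighted by $\exp(-\sum_{e\in B}V_e(\sigma_x,\sigma_y))$. In the definition of a metastate, replace (M3) by:
\begin{itemize}
\item[(M3$'$)] For every finite $B$, the family $V_B$ is independent of $(V_{B^c},\Gamma^{(B)})$.
\end{itemize}

\begin{thm}
Under (\ref{supp}), every limit point of $(\PP_L)$ is a metastate, and Theorem \ref{main} holds for every metastate.
\end{thm}

\pf On a large torus, $\Gamma_L^{(B)}$ does not depend on $V_B$. The map $(V,\Gamma)\mapsto\Gamma^{(B)}$ is continuous, and independence is preserved by weak limits. This gives (M3$'$). Properties (M1) and (M2) follow as before.

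In the proof of Theorem \ref{main}, Gaussianity was used only to obtain (\ref{tr}) for $w=\exp\sum_{e\in B}\psi_e(\xi_e)$ with $\psi_e$ continuous. For $v\in C(S\times S)^B$, let $\langle\cdot\rangle^v$ refer to $\Gamma^{(B)}$ reweighted by $\exp\sum_{e\in B}v_e(\sigma_x,\sigma_y)$. For a bounded Borel function $G$ of $V_{B^c}$, put
\[
\Delta(v)=\E[G\langle fh(\sigma^1)\rangle^v]-\E'[G\langle f'h(\sigma^1)\rangle^v].
\]
This function is continuous in $v$. Since $f$ and $f'$ do not depend on $V_B$, (M3$'$) gives, for every bounded Borel function $G_1$ of $V_B$,
\[
\E[G_1G\langle fh(\sigma^1)\rangle_w]-\E'[G_1G\langle f'h(\sigma^1)\rangle_w]=\E[G_1\Delta(V_B+\psi\circ\xi)].
\]
For $\psi=0$ the left side vanishes by hypothesis. Hence $\Delta(V_B)=0$ almost surely, and $\Delta=0$ on $\mathcal V^B$ by continuity. By (\ref{supp}), the right side vanishes for every $\psi$. This proves (\ref{tr}) for $w$, and the rest of the proof is unchanged. \eop

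\subsection{A remark on finite dimensional disorder}

Proposition \ref{dense} uses edge factors that oscillate at arbitrarily high frequency. They are not available for Ising spins, for the gauge glass with finitely many harmonics, or for the elastic manifold with disorder on the sites alone. In those models, the proof of Proposition \ref{transfer} gives (\ref{tr}) only for the weights produced by the disorder and for their limits. We do not know whether (\ref{UM}) holds for them in fixed dimension.

\begin{thebibliography}{99}

\bibitem{AC} M. Aizenman and P. Contucci. On the stability of the quenched state in mean-field spin-glass models. J. Stat. Phys. {\bf 92}, 765--783 (1998).

\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. Comm. Math. Phys. {\bf 130}, 489--528 (1990).

\bibitem{AA} L.-P. Arguin and M. Aizenman. On the structure of quasi-stationary competing particle systems. Ann. Probab. {\bf 37}, 1080--1113 (2009).

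\bibitem{AD} L.-P. Arguin and M. Damron. Short-range spin glasses and random overlap structures. J. Stat. Phys. {\bf 143}, 226--250 (2011).

\bibitem{ANS} L.-P. Arguin, C.M. Newman and D.L. Stein. Thermodynamic identities and symmetry breaking in short-range spin glasses. Phys. Rev. Lett. {\bf 115}, 187202 (2015).

\bibitem{AL} P.M. Aronow and P. Lopatto. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442.

\bibitem{ALMP} P.M. Aronow, P. Lopatto, E. Marinari and G. Parisi. The local overlap law for the Edwards-Anderson model in high dimension. arXiv:2612.47098.

\bibitem{BK} G. Ben Arous and P. Kivimae. The Larkin mass and replica symmetry breaking in the elastic manifold. arXiv:2410.22601.

\bibitem{BL} H.J. Brascamp and E.H. Lieb. On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. J. Funct. Anal. {\bf 22}, 366--389 (1976).

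\bibitem{CG} P. Contucci and C. Giardin\`a. The Ghirlanda-Guerra identities. J. Stat. Phys. {\bf 126}, 917--931 (2007).

\bibitem{CMS} P. Contucci, E. Mingione and S. Starr. Factorization properties in $d$-dimensional spin glasses. Rigorous results and some perspectives. J. Stat. Phys. {\bf 151}, 809--829 (2013).

\bibitem{CJK} C. Cotar, B. Jahnel and C. K\"ulske. Extremal decomposition for random Gibbs measures: from general metastates to metastates on extremal random Gibbs measures. arXiv:1810.07761.

\bibitem{DC} G. De las Cuevas and T.S. Cubitt. Simple universal models capture all classical spin physics. Science {\bf 351}, 1180--1183 (2016).

\bibitem{EA} S.F. Edwards and P.W. Anderson. Theory of spin glasses. J. Phys. F {\bf 5}, 965--974 (1975).

\bibitem{FH} D.S. Fisher and D.A. Huse. Equilibrium behavior of the spin-glass ordered phase. Phys. Rev. B {\bf 38}, 386--411 (1988).

\bibitem{Ge} H.-O. Georgii. Gibbs Measures and Phase Transitions (2nd ed.). De Gruyter (2011).

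\bibitem{GG} S. Ghirlanda and F. Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. J. Phys. A {\bf 31}, 9149--9155 (1998).

\bibitem{LR} O.E. Lanford and D.W. Robinson. Statistical mechanics of quantum spin systems. III. Comm. Math. Phys. {\bf 9}, 327--338 (1968).

\bibitem{MP} M. M\'ezard and G. Parisi. Replica field theory for random manifolds. J. Physique I {\bf 1}, 809--836 (1991).

\bibitem{MPV} M. M\'ezard, G. Parisi and M.A. Virasoro. Spin Glass Theory and Beyond. World Scientific (1987).

\bibitem{NRS} C.M. Newman, N. Read and D.L. Stein. Proof of single-replica equivalence in short-range spin glasses. Phys. Rev. Lett. {\bf 130}, 077102 (2023).

\bibitem{NS} C.M. Newman and D.L. Stein. Metastate approach to thermodynamic chaos. Phys. Rev. E {\bf 55}, 5194--5211 (1997).

\bibitem{Pa} D. Panchenko. The Parisi ultrametricity conjecture. Ann. of Math. {\bf 177}, 383--393 (2013).

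\bibitem{Pb} D. Panchenko. The Sherrington-Kirkpatrick Model. Springer (2013).

\bibitem{Pc} D. Panchenko. The free energy in a multi-species Sherrington-Kirkpatrick model. Ann. Probab. {\bf 43}, 3494--3513 (2015).

\bibitem{PR} G. Parisi and F. Ricci-Tersenghi. On the origin of ultrametricity. J. Phys. A {\bf 33}, 113--129 (2000).

\bibitem{Pi} J. Pitman. Combinatorial Stochastic Processes. Lecture Notes in Math., Vol. 1875. Springer (2006).

\bibitem{Re} N. Read. Structural analysis of Gibbs states and metastates in short-range classical spin glasses: indecomposable metastates, dynamically-frozen states, and metasymmetry. arXiv:2406.13071.

\bibitem{Ru} D. Ruelle. A mathematical reformulation of Derrida's REM and GREM. Comm. Math. Phys. {\bf 108}, 225--239 (1987).

\end{thebibliography}
\end{document}
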